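\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\GL}{{\mathrm{GL}_2^+(\R)}}
\newcommand{\bk}{{\mathbf k}}

\begin{document}

\title{Ergodicity of directional flows in generic polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
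\keywords{Polygonal billiard, infinite translation surface, recurrence, orbit closure}
\subjclass{Primary 37C83, 37A40; Secondary 32G15}

\begin{abstract}
By studying separating cylinders on flat surfaces attached to polygons with
dyadic angles, we prove that the billiard flow in a Baire generic $n$-gon,
for any $n\ge 3$, is conservative and ergodic on almost all of its invariant
surfaces. These surfaces have infinite area. In particular, almost every
trajectory in a generic triangle returns exactly parallel to itself.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ergodicity on invariant surfaces}

Kerckhoff, Masur and Smillie \cite{KMS} proved that the billiard flow in a
rational polygon is ergodic on almost every invariant surface. We show here
that the same is true in a generic polygon, where the invariant surfaces have
infinite area and even recurrence was not known. ``Generic'' is meant in the
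sense of Baire category, with the number of sides fixed.

Let $\CP_n\subset\C^n$ be the open set of simple polygons with vertices
$v_1,\dots,v_n$, listed counterclockwise, and with no angle equal to $\pi$.
We write the angles of $P\in\CP_n$ as $\pi\theta_1,\dots,\pi\theta_n$. The
\emph{angle vector} $\theta$ lies in
\[
\Theta_n=\Big\{\theta\in(0,2)^n:\ \sum\theta_j=n-2\Big\}.
\]
The polygons with a given angle vector form a manifold, and ``almost every''
such polygon refers to its Lebesgue measure class.

Let $G(P)\subset O(2)$ be the group generated by the linear parts of the
reflections in the sides. Its rotation subgroup is generated by the numbers
$e^{2\pi i\theta_j}$, and the rank of this abelian group is the \emph{rank} of
$P$. Rational polygons have rank $0$ and generic $n$-gons have rank $n-1$.

A trajectory starting in the direction $\xi\in S^1$ stays in the
\emph{invariant surface} $P\times G(P)\xi$. Following \cite{Z-K}, we glue the
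copies $gP$, $g\in G(P)$, along their sides and remove the vertices. The result
is a translation surface $S(P)$. For all but countably many $\xi$, the billiard
flow on $P\times G(P)\xi$ is the straight line flow on $S(P)$ in the direction
$\xi$. It preserves area, and the area is infinite unless $P$ is rational.

We call $P$ \emph{directionally ergodic} if this flow is conservative and
ergodic for almost every $\xi$.

\begin{thm}\label{THM1}
For every $n\ge3$, the directionally ergodic polygons contain a dense
$G_\delta$ subset of $\CP_n$. Moreover, for every $\theta$ in a dense
$G_\delta$ subset of $\Theta_n$, almost every polygon with angle vector
$\theta$ is directionally ergodic.
\end{thm}

Almost every orbit of a conservative ergodic flow enters any given set of
positive measure at arbitrarily large times. Fubini's theorem therefore gives
the following.

\begin{cor}\label{COR1}
In a generic $n$-gon $P$, almost every trajectory comes back arbitrarily close
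to its starting point, at arbitrarily large times, with exactly its initial
direction $\xi$. It also takes each direction in $G(P)\xi$ infinitely often.
\end{cor}

Whether the directional flows of irrational polygons are recurrent is an old
problem. See \cite{G-T,T} for the billiard formulation and \cite{Va,DHV} for
the surfaces $S(P)$.

\begin{rem}\label{REM1}
The earlier positive results concern rank one. Recurrence was proved for right
triangles in \cite{CHK} and for generalized parallelograms in \cite{G-T}.
Troubetzkoy \cite{T} showed that almost every trajectory returns parallel to
itself in a rank one polygon whose billiard flow is ergodic. In rank one the
direction is essentially recorded by a $\Z$-valued cocycle, and such a cocycle
over an ergodic system is recurrent as soon as its mean is zero \cite{A}. This
fails for $\Z^d$ when $d\ge2$. We know of no earlier polygon of rank at least
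two for which recurrence in almost every direction had been established.
\end{rem}

\begin{rem}\label{REM2}
Theorem \ref{THM1} should be distinguished from results on the finite Liouville
measure of the three-dimensional phase space. That measure is ergodic
\cite{KMS} and weakly mixing \cite{C-F} for generic polygons, and the recent
preprints \cite{O1,O2} establish both properties for all irrational triangles.
For an irrational polygon, directional ergodicity implies ergodicity of the
Liouville measure. But each invariant surface is a null set of the phase space,
and those results do not say that a trajectory ever regains its initial
direction.
\end{rem}

\subsection{Abelian covers of rational billiards}\label{SSCOVER}

The compact surfaces $S(P)$ of rational polygons are poor approximations to
those of generic polygons, since an orbit which returns on the former need not
return on the latter. So we work with a surface whose topology does not depend
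on the angles.

Let $D(P)$ be the double of $P$ with the vertices removed, a flat sphere with
$n$ punctures. The group $A=H_1(D(P),\Z)\cong\Z^{n-1}$ is generated by small
positive loops $e_j$ around the $v_j$, subject to $\sum e_j=0$. Let
$Y(P)\to D(P)$ be the maximal abelian cover. We let $A$ act so that a lift of a
loop of class $a$ which starts at $y$ ends at $ay$. The form $dz$ on one copy of
$P$ extends to a nowhere vanishing holomorphic form $\omega$ on $Y(P)$, and
\begin{equation}\label{E1}
a^*\omega=\chi(a)\,\omega,\qquad \chi(e_j)=e^{2\pi i\theta_j}.
\end{equation}
Thus $Y(P)$ is a translation surface and $S(P)=Y(P)/\ker\chi$. The two agree
when $P$ has rank $n-1$. When $P$ is rational, $Y(P)$ is a $\Z^{n-1}$-cover of
$S(P)$, infinitely branched at the cone points.

\begin{thm}\label{THM2}
For every $n\ge 3$ there is a dense set of rational vectors
$\theta\in\Theta_n$ with the following property. For almost every polygon $P$
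with angle vector $\theta$, the straight line flow on $Y(P)$ is ergodic in
almost every direction.
\end{thm}

These vectors are described explicitly in \S\ref{SSDYADIC}. Some choice is
natural here, since periodic translation surfaces are often non-ergodic in
almost every direction \cite{F-U}.

\subsection{Separating cylinders}

Long thin cylinders on a compact surface can force invariant functions on an
abelian cover to be periodic. This is the method of Hubert and Weiss
\cite{H-W}. It requires infinitely many cylinders with the \emph{same} class in
the deck group, whereas the class of a long cylinder is usually large and hard
to control.

We use cylinders whose core curves \emph{separate} the quotient of $S(P)$ by the
rotation through $\pi$. The class in $A$ of such a curve depends only on the
cone points it encloses, and finitely many such classes span $A\otimes\Q$. The
closest earlier idea is that of Avila and Hubert \cite{A-H}, who proved
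recurrence of the wind-tree model using cylinders whose class vanishes for a
topological reason. Our cylinders are supplied by an orbit closure computation,
for which we adapt a technique of Mirzakhani and Wright \cite{M-W}. The final
category argument is of the kind used in \cite{Z-K,KMS} and, in infinite
measure, in \cite{M-T}.

Section \ref{SEC2} proves both theorems, assuming one proposition on
Teichm\"uller rays. That proposition is proved in Section \ref{SEC3} by Hodge
theory.

\section{Proofs of Theorems \ref{THM1} and \ref{THM2}}\label{SEC2}

\subsection{Dyadic polygons}\label{SSDYADIC}

Let $\theta\in\Theta_n$ be rational, with $\theta_j=p_j/q_j$ in lowest terms,
and put $N=\max q_j$. We call $\theta$ \emph{admissible} if
\begin{itemize}
\item[(A1)] the $q_j$ are powers of $2$, and $N\ge 4q_n$;
\item[(A2)] the $p_j$ are pairwise distinct, $p_j\ge5$ for all $j$, and
$\gcd(p_1,\dots,p_n)=1$;
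\item[(A3)] there are an integer $m\equiv2\pmod 4$ and numbers
$\varepsilon_j\in m\theta_j+\Z$ such that $|\varepsilon_j|<\theta_j$ and
$\sum\varepsilon_j=0$.
\end{itemize}
These conditions imply that $q_j\ge4$, that $p_j$ is odd, and that $N\ge16$.

\begin{lem}\label{LEMDENSE}
Admissible vectors are dense in $\Theta_n$.
\end{lem}

\begin{proof}
Let $O\subset\Theta_n$ be open and nonempty. We may assume that
$\theta_1\ne\theta_2$ on $O$ and that the $\theta_j$ are bounded away from $0$
there. Choose $\theta^0\in O$ and an odd integer $M$ with $M\theta^0\in\Z^n$.
Then (A3) holds near $\theta^0$ with $m=2M$ and
$\varepsilon_j=m(\theta_j-\theta_j^0)$. After shrinking $O$, we may assume that
(A3) holds on $O$ and that $O$ is a product of intervals in the coordinates
$\theta_2,\dots,\theta_n$.

Choose dyadic numbers $\theta_n,\theta_{n-1},\dots,\theta_2$ in these intervals,
in this order. Take $q_n$ large, each further denominator much larger than the
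previous one, and $p_2$ prime to $2p_n$. Then $q_1=q_2=N$ and
$5\le p_n<\dots<p_3<\min(p_1,p_2)$. Also $p_1\ne p_2$ because
$\theta_1\ne\theta_2$. So (A1) and (A2) hold.
\end{proof}

Let $P$ have an admissible angle vector. Write $Y=Y(P)$,
$\Lambda=\ker\chi$ and $\zeta=e^{2\pi i/N}$. Let $X$ be the compact translation
surface which completes $Y/\Lambda$, and let $\Sigma\subset X$ be the set of
points over the vertices. There are $N/q_j$ points over $v_j$, each of cone
angle $2\pi p_j$. The group $A/\Lambda$ is cyclic of order $N$, generated by an
automorphism $T$ of $X$ with $T^*\omega=\zeta\omega$.

The involution $\iota=T^{N/2}$ satisfies $\iota^*\omega=-\omega$. The
stabilizer of a point over $v_j$ has even order $q_j$, so the fixed set of
$\iota$ is exactly $\Sigma$. Thus $\omega^2$ descends to a quadratic
differential on
\[
Q=X/\iota .
\]
It has $N/q_j$ zeros over $v_j$, each of odd order
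\begin{equation}\label{E2}
d_j=p_j-2\ge3 .
\end{equation}
By (A2), the order of a zero determines the vertex under it.

Let $\QQ$ be the stratum of quadratic differentials containing $Q$. By (A1)
there are at least six zeros, and hence the genus is at least six. Lanneau
\cite{L} proved that in genus at least five a stratum is connected unless it
belongs to one of three families, all having at most four singularities. So
$\QQ$ is connected.

\subsection{Dynamics along separating cylinders}

Let $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $r_\xi$ be the rotation which
takes $\xi$ to the upward vertical. Let $\QQ_*\subset\QQ$ be the set of surfaces
with the same area as $Q$. We need the following two propositions.

\begin{prop}\label{PROPRAY}
Let $\theta$ be admissible. For almost every $P$ with angle vector $\theta$,
and then for almost every $\xi$, the ray $\{g_tr_\xi Q\}_{t\ge0}$ enters every
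nonempty open subset of $\QQ_*$ at arbitrarily large times.
\end{prop}

\begin{prop}\label{PROPGD}
Let $\E_n$ be the set of $P\in\CP_n$ such that the flow on $Y(P)$ is ergodic in
almost every direction. Then
\begin{itemize}
\item $\E_n$ is a $G_\delta$ subset of $\CP_n$;
\item the set of $\theta$ such that almost every polygon with angle vector
$\theta$ lies in $\E_n$ is a $G_\delta$ subset of $\Theta_n$.
\end{itemize}
\end{prop}

They are proved in Section \ref{SEC3} and \S\ref{SSGD} respectively.

\begin{proof}[Proof of Theorem \ref{THM1}, assuming Theorem \ref{THM2}]
The lines containing the sides of a polygon can be moved independently. So
$\CP_n$ has local coordinates consisting of $\theta$, the direction of the first
side, and the signed distances from the origin to the $n$ lines. In particular
the map $\CP_n\to\Theta_n$ is open. By Theorem \ref{THM2}, both sets in
Proposition \ref{PROPGD} are dense.

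If the flow on $Y(P)$ in some direction is ergodic, so is the flow on its
quotient $S(P)$. By the Hopf decomposition, an ergodic measure preserving flow
is either conservative or carried by a single orbit. The second case is
impossible, since orbits have area zero. So every $P\in\E_n$ is directionally
ergodic.
\end{proof}

For Theorem \ref{THM2} we use a form of the essential value argument of
\cite{H-W}. Cylinders are open and contain no cone points. The \emph{class} of
an oriented closed curve on $X$ or $Q$ which avoids the cone points is the class
in $A$ of its projection to $D(P)$.

\begin{lem}\label{LEMESS}
Suppose that the vertical flow on $X$ is ergodic, and let $\lambda\in\Lambda$.
Suppose that $X$ contains cylinders $C_i$ of areas $a_i$, whose core curves have
class $\lambda$ and holonomy vectors $(x_i,y_i)$, with
\begin{equation}\label{E3}
\inf_i a_i>0,\qquad y_i\to+\infty,\qquad |x_i|\,y_i\le a_i/4 .
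\end{equation}
Then every $F\in L^\infty(Y)$ invariant under the vertical flow satisfies
$F\circ\lambda=F$.
\end{lem}

\begin{proof}
Write $\phi_t$ and $h_t$ for the vertical and horizontal flows. Since
$a_i\le\area(X)$, we have $x_i\to0$. Put $w_i=a_i/y_i$. The cylinder $C_i$ is
the quotient of the plane strip
\[
0<\eta_i<w_i,\qquad \eta_i(x,y)=x-x_iy/y_i,
\]
by the translation $(x_i,y_i)$. The map from the strip to $X$ lifts to $Y$, and
every lift carries this translation to $\lambda$.

Let $C_i'\subset C_i$ be the middle third, $w_i/3<\eta_i<2w_i/3$. In time
$|t|\le y_i$ the vertical flow changes $\eta_i$ by
$|tx_i|/y_i\le|x_i|\le w_i/4$. This has two consequences.

First, $\area(\phi_tC_i'\setminus C_i')\le|tx_i|\to0$ for each fixed $t$. So
every weak-$*$ limit in $L^\infty(X)$ of the indicator functions of the $C_i'$
is invariant, and hence constant. After passing to a subsequence,
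\begin{equation}\label{E4}
1_{C_i'}\to c\quad\text{weak-}*,
\end{equation}
where $c>0$ because $\area(C_i')=a_i/3$.

Second, if $z\in Y$ lies over $C_i'$, its orbit stays over $C_i$ until time
$y_i$, and $\phi_{y_i}(z)=\lambda\,h_{-x_i}(z)$. Therefore
\begin{equation}\label{E5}
F(z)=F\big(\lambda\, h_{-x_i}(z)\big)
\quad\text{for almost every $z$ over } C_i'.
\end{equation}

Let $B\subset Y$ be a small flat disc with compact closure which projects
injectively to $X$. By \eqref{E5} and the continuity of translations in $L^1$,
\[
\int_B 1_{C_i'}\,|F\circ\lambda-F|
\le\int_B|F\circ\lambda-F\circ\lambda\circ h_{-x_i}|\longrightarrow0 .
\]
By \eqref{E4} the left side tends to $c\int_B|F\circ\lambda-F|$. So
$F\circ\lambda=F$ on $B$, and countably many such discs cover $Y$.
\end{proof}

The cylinders will come from the next lemma, which is proved in \S\ref{SSSEP}.

\begin{lem}\label{LEMSEP}
Split the list of orders of the zeros in $\QQ$ into two sublists, each with sum
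congruent to $2$ modulo $4$. Then some surface in $\QQ$ has a cylinder whose
core curve separates it, and such that the orders of the zeros on the two sides
are given by the two sublists.
\end{lem}

\begin{proof}[Proof of Theorem \ref{THM2}]
By Lemma \ref{LEMDENSE}, it suffices to treat a polygon $P$ which has an
admissible angle vector and satisfies the conclusion of Proposition
\ref{PROPRAY}.

For $j<n$, choose $c_j\in\{1,3\}$ with $d_j+c_jd_n\equiv2\pmod4$. This is
possible because $d_j$ and $d_n$ are odd. Let $Z_j$ be the list consisting of
$d_j$ and $c_j$ copies of $d_n$, and let $Z_n=(d_n,d_n)$. There are at least
four zeros of order $d_n$, so each $Z_j$ is a sublist of the list of orders. Its
sum is $2$ modulo $4$. The same holds for its complement, since the sum of all
the orders is divisible by $4$.

Suppose that a simple closed curve on $Q$ bounds a subsurface whose zeros have
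the orders $Z_j$. In the complement of the zeros, the curve is homologous to the
sum of small loops around the enclosed zeros. A small loop around a zero over
$v_l$ has class $(q_l/2)e_l$. Since the order of a zero determines its vertex,
the curve has class $\pm\lambda_j$, where
\begin{equation}\label{E6}
\lambda_j=\frac{q_j}{2}\,e_j+c_j\,\frac{q_n}{2}\,e_n\quad(j<n),
\qquad \lambda_n=q_ne_n .
\end{equation}
As $\chi((q_l/2)e_l)=-1$ for all $l$, the $\lambda_j$ lie in $\Lambda$. They
span $A\otimes\Q$, so they generate a subgroup $\Lambda_0\subset\Lambda$ of
finite index. Thus $Y/\Lambda_0$ completes to a compact connected translation
surface $X_0$ covering $X$. By \cite{KMS}, the flow on $X_0$, and hence that on
$X$, is ergodic in almost every direction.

Fix such a direction $\xi$ for which Proposition \ref{PROPRAY} also holds, and
rotate so that $\xi$ is vertical. For $\delta>0$, let $\U_j\subset\QQ_*$ be the
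set of surfaces having a cylinder $C$ such that
\begin{itemize}
\item the core curve of $C$ bounds a subsurface whose zeros have the orders
$Z_j$;
\item the holonomy $\pm(x,y)$ of the core curve and the area of $C$ satisfy
\[
y>\delta,\qquad \area(C)>\delta,\qquad |x|y<\area(C)/4 .
\]
\end{itemize}
This set is open, because cylinders persist under small deformations. For small
$\delta$ it is nonempty: take the surface of Lemma \ref{LEMSEP}, rescale it, and
rotate its cylinder to the vertical. We fix such a $\delta$.

Then $g_{t_i}Q\in\U_j$ for some sequence $t_i\to\infty$. The map
$g_{t_i}^{-1}$ preserves areas and the product $|x|y$, and it multiplies $y$ by
$e^{t_i}$. So $Q$ itself has cylinders satisfying \eqref{E3} whose core curves
have class $\pm\lambda_j$. Each of them lifts isometrically to two cylinders on
$X$, exchanged by $\iota$. The upward core curves of the two lifts project to
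the two orientations of the core curve on $Q$. Hence one of them has class
$\lambda_j$.

By Lemma \ref{LEMESS}, every invariant $F\in L^\infty(Y)$ is invariant under
each $\lambda_j$. So it descends to an invariant function on $X_0$, which is
constant.
\end{proof}

\subsection{Construction of separating cylinders}\label{SSSEP}

\begin{proof}[Proof of Lemma \ref{LEMSEP}]
Let $(b_1,\dots,b_r)$ be one of the two sublists. The $b_l$ are odd and at least
$3$, and their sum is $2$ modulo $4$. So $r$ is even, $r\ge2$, and the list
\[
(b_1+b_2-2,\ b_3,\dots,b_r)
\]
has a positive sum divisible by $4$. It is the list of orders of a holomorphic
quadratic differential on a compact connected surface. For $r=2$, take the
square of an abelian differential with a single zero. For $r\ge4$ there are at
least three zeros, and we use the theorem of Masur and Smillie \cite{M-S} that
the only empty strata of non-square quadratic differentials are
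$\QQ(\emptyset)$, $\QQ(1,-1)$, $\QQ(3,1)$ and $\QQ(4)$.

Near the zero of even order $b_1+b_2-2$, the differential is the square of a
holomorphic $1$-form. The local surgery of \cite[\S4.2]{K-Z} breaks this zero
into two zeros of the even orders $b_1-1$ and $b_2-1$, joined by a horizontal
saddle connection of any sufficiently small length $s$. Cut the surface open
along that saddle connection. We get a connected surface with one horizontal
boundary circle of length $2s$, having two corners with angles $(b_1+1)\pi$ and
$(b_2+1)\pi$.

Do the same for the other sublist, with the same $s$, and join the two boundary
circles by a horizontal cylinder of circumference $2s$. The gluing maps have the
form $z\mapsto\pm z+\text{const}$, so the result carries a quadratic
differential. Each corner gains an angle $\pi$. Thus the two corners above
become zeros of orders $b_1$ and $b_2$, and likewise on the other side. The
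surface lies in $\QQ$, and the inserted cylinder separates it as required.
\end{proof}

\subsection{Proof of Proposition \ref{PROPGD}}\label{SSGD}

For a measure preserving flow $\phi_t$ on a $\sigma$-finite space, put
$M_sf=s^{-1}\int_0^sf\circ\phi_t\,dt$. Each $M_s$ is a contraction of $L^1$. We
use the standard fact that the flow is ergodic if and only if
\begin{equation}\label{E7}
\inf_{s>0}\|M_sf\|_1=0\quad\text{for all }f\in L^1\text{ with }\int f=0 .
\end{equation}
Indeed, suppose that the flow is ergodic. By the Hahn--Banach theorem, the
functions $u-u\circ\phi_t$ with $u\in L^1$ span a dense subspace of the
functions of integral zero. On that subspace $\|M_sf\|_1\to0$ as $s\to\infty$,
which gives \eqref{E7}. Conversely, a bounded invariant function $F$ satisfies
$\int Ff=\int F\,M_sf$. So \eqref{E7} implies that $F$ annihilates all
functions of integral zero, and $F$ is constant.

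Fix $P_0\in\CP_n$ and triangulate it by diagonals. The triangulation persists
for $P$ in a neighborhood $U$ of $P_0$, and the resulting piecewise affine maps
identify $Y(P)$ with $Y(P_0)$. The area measure $\mu_P$ of $Y(P)$ then has a
density with respect to $\mu_{P_0}$ which takes finitely many positive values,
each continuous in $P$. Write $M_s^{P,\xi}$ for the averages along the flow on
$Y(P)$ in the direction $\xi$.

We claim that for $f\in C_c(Y(P_0))$ and fixed $s$, the map
$(P,\xi)\mapsto M_s^{P,\xi}f$ is continuous into $L^1(\mu_{P_0})$. We may assume
$f\ge0$. Let $(P_l,\xi_l)\to(P,\xi)$. For almost every point, the orbit under
$(P,\xi)$ is defined on $[0,s]$, and the orbits under $(P_l,\xi_l)$ converge to
it uniformly on that interval. So the averages converge almost everywhere.
Moreover
\[
\int M_s^{P_l,\xi_l}f\,d\mu_{P_l}=\int f\,d\mu_{P_l}
\longrightarrow\int f\,d\mu_P=\int M_s^{P,\xi}f\,d\mu_P .
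\]
Since the densities converge uniformly, Scheff\'e's lemma proves the claim.

Choose a nonzero $f_0\ge0$ in $C_c(Y(P_0))$, and a sequence $f_1,f_2,\dots$ in
$C_c(Y(P_0))$ which is dense in $L^1$. The functions
\[
f_{i,P}=f_i-\frac{\mu_P(f_i)}{\mu_P(f_0)}\,f_0
\]
are dense among the functions of integral zero in $L^1(\mu_P)$. By the claim,
the sets
\[
O_{i,l}=\Big\{(P,\xi)\in U\times S^1:\
\inf_{s>0}\|M_s^{P,\xi}f_{i,P}\|_{L^1(\mu_P)}<1/l\Big\}
\]
are open. By \eqref{E7}, their intersection is the set of $(P,\xi)$ for which
the flow on $Y(P)$ is ergodic.

So $P\in U$ lies in $\E_n$ exactly when the fiber of every $O_{i,l}$ over $P$
has full measure in $S^1$. By Fatou's lemma, the measure of the fiber of an open
set is lower semicontinuous. Hence $\E_n\cap U$ is a $G_\delta$ set. Covering
$\CP_n$ by countably many such $U$, we see that the complement of $\E_n$ is an
$F_\sigma$ set.

For the second assertion, take each $U$ to be a bounded box $U_1\times U_2$ in
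the coordinates used in the proof of Theorem \ref{THM1}, with
$U_1\subset\Theta_n$. Apply the same argument to the fibers of $O_{i,l}$ in
$U_2\times S^1$. It shows that the $\theta\in U_1$ for which
$(\{\theta\}\times U_2)\setminus\E_n$ has positive measure form an $F_\sigma$
set. The union of these sets over countably many boxes covering $\CP_n$ is the
complement of the set in question. \qed

\section{Orbit Closures Associated to Dyadic Polygons}\label{SEC3}

We now prove Proposition \ref{PROPRAY}. The main point is that the orbit of $Q$
is dense in $\QQ$. As in \cite{M-W}, we place one eigenspace of $T$ in the
tangent space of the orbit closure, and reach the others through Galois
conjugation and the variation of the Hodge structure. For dyadic angles a single
factorization of $\omega^2$, provided by (A3), is enough.

Let $\HH$ be a stratum of abelian differentials, and let
$\pr:H^1(X,\Sigma;\C)\to H^1(X,\C)$ be the natural map. We use the following
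results.

\begin{itemize}
\item[(F1)] \cite{E-M,EMM} The closure $\M$ of a $\GL$-orbit in $\HH$ is an
affine invariant submanifold. That is, it is a properly immersed connected
suborbifold whose local branches are, in period coordinates, linear subspaces
of $H^1(X,\Sigma;\C)$ defined over $\R$. There are only countably many affine
invariant submanifolds in $\HH$.

\item[(F2)] \cite{W,AEM,Fi} There are a number field $\bk\subset\R$ and a
decomposition of flat bundles over $\M$,
\[
H^1=\Big(\bigoplus_{\rho:\,\bk\to\C}V_\rho\Big)\oplus W,
\qquad V_{\mathrm{id}}=\pr(T\M),
\]
such that $\sigma V_{\mathrm{id}}=V_{\sigma|_\bk}$ for each $\sigma\in\Aut(\C)$,
acting on $H^1(X,\Q)\otimes\C$. The $V_\rho$ are simple, symplectic and pairwise
non-isomorphic, hence pairwise orthogonal for the cup product. Each $V_\rho$ is
a subvariation of Hodge structure.

\item[(F3)] \cite{C-E} For every translation surface $X$ of area one and almost
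every $\xi$, the ray $g_tr_\xi X$ equidistributes with respect to a probability
measure whose support is the area one locus of the orbit closure of $X$.
\end{itemize}

Fix an admissible $\theta$ and keep the notation of \S\ref{SSDYADIC}. Let $\HH$
be the stratum of $X$ and let $\M$ be the orbit closure of $X$. If several
branches of $\M$ pass through $X$, we fix one of them. Put
\[
E_\ell=\ker(T^*-\zeta^\ell)\subset H^1(X,\C),\qquad
H^-=\ker(\iota^*+1)=\bigoplus_{\ell\in(\Z/N)^\times}E_\ell .
\]
For odd $\ell$, the space $E_\ell$ is the first cohomology of $D(P)$ with
coefficients in a rank one local system having nontrivial monodromy at every
puncture. So $\dim E_\ell=n-2$. Since $\iota$ fixes $\Sigma$ pointwise, it acts
trivially on $\ker(\pr)$. Hence $\pr$ maps the $(-1)$-eigenspace of $\iota^*$ in
$H^1(X,\Sigma;\C)$ isomorphically onto $H^-$.

\begin{lem}\label{LEME1}
For almost every $P$ with angle vector $\theta$, we have
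$E_1\subset V_{\mathrm{id}}$.
\end{lem}

\begin{proof}
Translating or rotating $P$ does not change $\M$. So we may fix the directions
$u_1,\dots,u_n\in S^1$ of the sides, and describe $P$ by its side vectors. These
range over an open subset of the real vector space
\[
L=\Big\{(s_1,\dots,s_n):\ s_j\in\R u_j,\ \sum s_j=0\Big\},
\qquad\dim_\R L=n-2 .
\]
Locally in $P$, identify the groups $H^1(X,\Sigma;\C)$ with one another. The
lifts of the sides generate $H_1(X,\Sigma;\Z)$, and the period of $\omega$ on a
lift of the $j$-th side is $s_j$ times a fixed root of unity. So
$P\mapsto[\omega]$ is the restriction of a real linear map
$\Pi:L\to H^1(X,\Sigma;\C)$. Its image lies in the $\zeta$-eigenspace of $T^*$.

The space $L$ lies in the real form $\bigoplus\R u_j$ of $\C^n$, so a real basis
of $L$ is linearly independent over $\C$. As the $s_j$ are among the periods,
the complex span of $\Pi(L)$ has dimension $n-2$. Therefore $\pr$ maps this span
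onto $E_1$.

By (F1), only countably many linear subspaces $B$ occur as local branches of
affine invariant submanifolds. For each of them, $\Pi^{-1}(B)$ is either all of
$L$ or a null set. So for almost every $P$, each branch through $X$ contains
$\Pi(L)$, and with it the complex span of $\Pi(L)$.
\end{proof}

From now on $P$ satisfies the conclusion of Lemma \ref{LEME1}.

\begin{lem}\label{LEMFACT}
There are holomorphic $1$-forms $\alpha\in E_{1+m}$ and $\beta\in E_{1-m}$ on
$X$ such that $\alpha\beta=\omega^2$.
\end{lem}

\begin{proof}
Identify the completion of $D(P)$ with the Riemann sphere, using a coordinate
$w$ which takes finite values $w_j$ at the vertices. The Schwarz--Christoffel
formula gives
\[
\omega=c\prod_j(w-w_j)^{\theta_j-1}\,dw,\qquad c\ne0 .
\]
By (A3) the exponents $\varepsilon_j-m(\theta_j-1)$ are integers. So
\[
u=\Big(\frac{\omega}{dw}\Big)^m\prod_j(w-w_j)^{\varepsilon_j-m(\theta_j-1)}
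\]
is a meromorphic function on $X$, and $T^*u=\zeta^mu$. Up to a constant, $u$ is
a branch of $\prod(w-w_j)^{\varepsilon_j}$. Its order at each point over $v_j$
is the integer $q_j\varepsilon_j$. It has no other zeros or poles, because
$\sum\varepsilon_j=0$.

By (A3) we have $|q_j\varepsilon_j|\le p_j-1$, and $p_j-1$ is the order of
$\omega$ at these points. So $\alpha=u\omega$ and $\beta=u^{-1}\omega$ are
holomorphic and have the required properties.
\end{proof}

\begin{lem}\label{LEMFIELD}
We have $\bk=\Q$ and $H^-\subset V_{\mathrm{id}}$.
\end{lem}

\begin{proof}
If $\sigma\in\Aut(\C)$ and $\sigma\zeta=\zeta^\ell$, then $\sigma E_1=E_\ell$.
So Lemma \ref{LEME1} and (F2) give
\begin{equation}\label{E8}
E_\ell\subset V_{\sigma|_\bk}.
\end{equation}
Distinct summands $V_\rho$ meet only in $0$. Hence every $\sigma$ fixing $\zeta$
is the identity on $\bk$. Thus $\bk\subset\Q(\zeta)\cap\R=\Q(\zeta+\zeta^{-1})$.

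Suppose that $\bk\ne\Q$. The field $\Q(\zeta+\zeta^{-1})$ is cyclic over $\Q$,
its degree is a power of $2$, and its quadratic subfield is $\Q(\sqrt2)$. So
$\sqrt2\in\bk$. The automorphism $\zeta\mapsto\zeta^\ell$ fixes $\sqrt2$ exactly
when $\ell\equiv\pm1\pmod8$. Since $m\equiv2\pmod4$, the residues of $1+m$ and
$1-m$ modulo $8$ are $3$ and $7$ in some order. By \eqref{E8}, the forms of
Lemma \ref{LEMFACT} then satisfy
\[
\alpha\in V_\rho,\qquad\beta\in V_{\rho'},\qquad\rho\ne\rho' .
\]

We obtain a contradiction from the usual first variation computation along the
Teichm\"uller flow (cf.\ \cite{Fo}). Since $V_\rho$ is a subvariation of Hodge
structure, $\alpha$ extends to a continuous family of holomorphic forms
$\alpha_t$ on $g_tX$ whose classes lie in $V_\rho$. Identify $g_tX$ with $X$ by
the affine map, and let $z$ be a flat coordinate on $X$, so that $\omega=dz$.
Then
\[
\alpha_t=a_t\,(\cosh t\,dz+\sinh t\,d\bar z),\qquad\beta=b\,dz,
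\]
for functions $a_t$ and $b$ on $X\setminus\Sigma$ with $a_0b=1$. The flat
bundles $V_\rho$ and $V_{\rho'}$ are orthogonal, so
\[
0=\int_X\alpha_t\wedge\beta=\sinh t\int_Xa_tb\;d\bar z\wedge dz .
\]
At distance $r$ from a point over $v_j$, both $a_t$ and $b$ are
$O(r^{-1+1/p_j})$, uniformly for small $t$. This justifies computing the cup
product by the integral above. It also lets us divide by $\sinh t$ and pass to
the limit $t\to0$ by dominated convergence. We find
$\int_Xd\bar z\wedge dz=0$, which is absurd.

So $\bk=\Q$, and \eqref{E8} gives $E_\ell\subset V_{\mathrm{id}}$ for every odd
$\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROPRAY}]
Passing to the canonical double cover defines a proper, $\GL$-equivariant map
$\QQ\to\HH$ which sends $Q$ to $X$. All the orders $d_j$ are odd, so the
covering involution always fixes every zero.

This map is injective. Indeed, two such involutions of one surface differ by a
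translation automorphism $\tau$ fixing every zero. Near a zero of cone angle
$2\pi p_j$ we have $\tau^{p_j}=\mathrm{id}$, and hence this holds everywhere.
Since $\gcd(p_1,\dots,p_n)=1$, we get $\tau=\mathrm{id}$.

We may therefore regard $\QQ$ as a closed invariant subset of $\HH$, and then
$\M\subset\QQ$. The period coordinates of $\QQ$ take values in the
$(-1)$-eigenspace of $\iota^*$ in $H^1(X,\Sigma;\C)$. By Lemma \ref{LEMFIELD},
\[
\dim\QQ=\dim H^-\le\dim V_{\mathrm{id}}\le\dim\M .
\]
So $\M$ has nonempty interior in $\QQ$. On the area one locus of the connected
stratum $\QQ$, the Teichm\"uller flow is ergodic for a measure of full support
\cite{M,Ve}. As $\M$ is closed and invariant, it follows that $\M=\QQ$. The
proposition now follows from (F3), after rescaling $X$ to area one.
\end{proof}

\begin{rem}\label{REM3}
All triangles with a given angle vector are similar. So for $n=3$, Theorem
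\ref{THM2} holds for every triangle with admissible angles.
\end{rem}

\section{An open question}

Our argument gives no bound on how long one must wait for a separating cylinder
as the denominator $N$ grows. For this reason it says nothing about the measure
of the set of angle vectors in Theorem \ref{THM1}.

\begin{q}
Is Lebesgue almost every triangle directionally ergodic? What about $n$-gons
with $n\ge4$?
\end{q}

The analogy with random walks on $\Z^{n-1}$ suggests that the answer may depend
on $n$.

Theorem \ref{THM1} also gives no information on any direction specified in
advance. The most interesting one is perpendicular to a side. Recurrence in that
direction would make almost every perpendicular trajectory periodic, as
Ruijgrok \cite{R} conjectured for triangles.

\begin{thebibliography}{EMM}

\bibitem[A]{A} G. Atkinson, Recurrence of co-cycles and random walks,
{\it J. London Math. Soc. (2)} {\bf 13} (1976), 486--488.

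\bibitem[AEM]{AEM} A. Avila, A. Eskin and M. M\"oller, Symplectic and isometric
$\mathrm{SL}(2,\R)$-invariant subbundles of the Hodge bundle,
{\it J. Reine Angew. Math.} {\bf 732} (2017), 1--20.

\bibitem[A-H]{A-H} A. Avila and P. Hubert, Recurrence for the wind-tree model,
{\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 37} (2020), 1--11.

\bibitem[C-E]{C-E} J. Chaika and A. Eskin, Every flat surface is Birkhoff and
Oseledets generic in almost every direction,
{\it J. Mod. Dyn.} {\bf 9} (2015), 1--23.

\bibitem[C-F]{C-F} J. Chaika and G. Forni, Weakly mixing polygonal billiards,
arXiv:2003.00890.

\bibitem[CHK]{CHK} B. Cipra, R. Hanson and A. Kolan, Periodic trajectories in
right-triangle billiards, {\it Phys. Rev. E} {\bf 52} (1995), 2066--2071.

\bibitem[DHV]{DHV} V. Delecroix, P. Hubert and F. Valdez,
{\it Infinite Translation Surfaces in the Wild}, arXiv:2403.05424.

\bibitem[E-M]{E-M} A. Eskin and M. Mirzakhani, Invariant and stationary measures
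for the $\mathrm{SL}(2,\R)$ action on moduli space,
{\it Publ. Math. IH\'ES} {\bf 127} (2018), 95--324.

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, Isolation,
equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on
moduli space, {\it Ann. of Math.} {\bf 182} (2015), 673--721.

\bibitem[Fi]{Fi} S. Filip, Semisimplicity and rigidity of the Kontsevich--Zorich
cocycle, {\it Invent. Math.} {\bf 205} (2016), 617--670.

\bibitem[Fo]{Fo} G. Forni, Deviation of ergodic averages for area-preserving
flows on surfaces of higher genus, {\it Ann. of Math.} {\bf 155} (2002), 1--103.

\bibitem[F-U]{F-U} K. Fr\c{a}czek and C. Ulcigrai, Non-ergodic $\Z$-periodic
billiards and infinite translation surfaces,
{\it Invent. Math.} {\bf 197} (2014), 241--298.

\bibitem[G-T]{G-T} E. Gutkin and S. Troubetzkoy, Directional flows and strong
recurrence for polygonal billiards, in {\it International Conference on
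Dynamical Systems (Montevideo, 1995)}, Pitman Res. Notes Math. Ser. {\bf 362},
1996, 21--45.

\bibitem[H-W]{H-W} P. Hubert and B. Weiss, Ergodicity for infinite periodic
translation surfaces, {\it Compos. Math.} {\bf 149} (2013), 1364--1380.

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur and J. Smillie, Ergodicity of billiard
flows and quadratic differentials, {\it Ann. of Math.} {\bf 124} (1986),
293--311.

\bibitem[K-Z]{K-Z} M. Kontsevich and A. Zorich, Connected components of the
moduli spaces of Abelian differentials with prescribed singularities,
{\it Invent. Math.} {\bf 153} (2003), 631--678.

\bibitem[L]{L} E. Lanneau, Connected components of the strata of the moduli
spaces of quadratic differentials,
{\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41} (2008), 1--56.

\bibitem[M-T]{M-T} A. M\'alaga Sabogal and S. Troubetzkoy, Ergodicity of the
Ehrenfest wind-tree model, {\it C. R. Math. Acad. Sci. Paris} {\bf 354} (2016),
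1032--1036.

\bibitem[M]{M} H. Masur, Interval exchange transformations and measured
foliations, {\it Ann. of Math.} {\bf 115} (1982), 169--200.

\bibitem[M-S]{M-S} H. Masur and J. Smillie, Quadratic differentials with
prescribed singularities and pseudo-Anosov diffeomorphisms,
{\it Comment. Math. Helv.} {\bf 68} (1993), 289--307.

\bibitem[M-W]{M-W} M. Mirzakhani and A. Wright, Full-rank affine invariant
submanifolds, {\it Duke Math. J.} {\bf 167} (2018), 1--40.

\bibitem[O1]{O1} OpenAI, Ergodicity of triangular billiards with an irrational
angle, preprint (2026), github.com/openai/math.

\bibitem[O2]{O2} OpenAI, Weak mixing of triangular billiards with an irrational
angle, preprint (2026), github.com/openai/math.

\bibitem[R]{R} Th. W. Ruijgrok, Periodic orbits in triangular billiards,
{\it Acta Phys. Polon. B} {\bf 22} (1991), 955--981.

\bibitem[T]{T} S. Troubetzkoy, Recurrence and periodic billiard orbits in
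polygons, {\it Regul. Chaotic Dyn.} {\bf 9} (2004), 1--12.

\bibitem[Va]{Va} F. Valdez, Infinite genus surfaces and irrational polygonal
billiards, {\it Geom. Dedicata} {\bf 143} (2009), 143--154.

\bibitem[Ve]{Ve} W. Veech, The Teichm\"uller geodesic flow,
{\it Ann. of Math.} {\bf 124} (1986), 441--530.

\bibitem[W]{W} A. Wright, The field of definition of affine invariant
submanifolds of the moduli space of abelian differentials,
{\it Geom. Topol.} {\bf 18} (2014), 1323--1341.

\bibitem[Z-K]{Z-K} A. Zemlyakov and A. Katok, Topological transitivity of
billiards in polygons, {\it Math. Notes} {\bf 18} (1975), 760--764.

\end{thebibliography}
\end{document}
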